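\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem*{thmstar}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\cA{\mathcal A}
\def\cO{\mathcal O}
\def\cT{\mathcal T}
\def\cZ{\mathcal Z}
\def\lip{{\rm Lip}}
\def\SL{{\rm SL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\begin{document}

\title[Sturmian and mixing potentials]{Sturmian and mixing potentials with absolutely continuous spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the spectrum of a discrete Schr\"odinger operator whose potential is an arbitrary H\"older function on a Sturmian subshift. Up to a null set, it is an open set of energies on which the spectrum is purely absolutely continuous. For a non-constant function this open set is empty if the coupling is weak, or if the dependence on distant symbols decays faster than every exponential. The proofs rest on a matrix version of the Lipschitz cohomological rigidity of Sturmian subshifts found by Huang, Jenkinson, Xu and Zhang.

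The open set need not be empty, so the zero-measure theorem for Sturmian potentials does not extend to the H\"older class. Our examples exist over every subshift without fixed points, and include exponentially mixing potentials of positive entropy. In fact every non-atomic invertible ergodic system is isomorphic to the shift on a bounded potential with an interval of absolutely continuous spectrum.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The standard model of a one-dimensional quasicrystal is a Schr\"odinger operator whose potential is read off from a Sturmian sequence. Its spectrum is a Cantor set of zero Lebesgue measure. This was proved by S\"ut\H{o} \cite{Sut} for the Fibonacci sequence, and by Bellissard, Iochum, Scoppola \& Testard \cite{BIST} in general. Damanik \& Lenz \cite{DL06}, building on \cite{Len}, allowed the potential at a site to be any non-constant function of finitely many neighbouring symbols. All of these proofs use Kotani's theorem \cite{Kot} on potentials with finitely many values.

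That theorem ceases to apply once the potential created by an atom has a tail, however small. Exponential tails correspond to H\"older functions on the subshift. Damanik \& Lenz \cite{DL22} proved that zero measure persists for a generic continuous function, but their result does not decide the H\"older case. To our knowledge it has remained open whether zero measure holds for all non-constant H\"older functions, or even for all those with Gaussian tails.

We settle this problem using an idea from ergodic optimization. Huang, Jenkinson, Xu \& Zhang \cite[Thm.~D]{HJXZ} showed that a Lipschitz function on a Sturmian subshift is cohomologous, with a Lipschitz transfer function, to a function of a single symbol. They used this to produce robust non-periodic maximizing measures. We prove the same for matrix cocycles with small Lyapunov exponent. The transfer matrices of a H\"older potential are thereby reduced to two matrices depending holomorphically on the energy, and the measure of the spectrum is governed by whether these commute (see Section \ref{sec:statement} for precise statements).

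\begin{thmstar}
For a non-constant H\"older function on a Sturmian subshift, the spectrum has positive measure if and only if it contains an interval of purely absolutely continuous spectrum. This does not happen at weak coupling, nor when the tails decay faster than every exponential. It does happen for some function in every H\"older class, on every Sturmian subshift.
\end{thmstar}

The examples bear on a second question: how disordered can an ergodic potential with absolutely continuous spectrum be? The Kotani--Last conjecture asserted that it must be almost periodic. Avila \cite{Avi} disproved this, with examples that can be weakly mixing, and other counterexamples were found in \cite{DY,VY,YZ}. We know of no earlier example that is mixing or has positive entropy. In the opposite direction, Avila, Damanik \& Zhang \cite{ADZ} excluded absolutely continuous spectrum for non-constant H\"older potentials over shifts of finite type that have a fixed point. Our construction shows that the fixed point cannot be dispensed with.

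\begin{thmstar}
Every subshift without fixed points carries a non-constant H\"older potential with an interval of purely absolutely continuous spectrum. Every invertible ergodic transformation of a non-atomic standard probability space is isomorphic to the shift on a bounded potential with such an interval.
\end{thmstar}

Thus absolutely continuous spectrum places no restriction on the isomorphism class of the dynamics. In particular it is compatible with the potential being isomorphic to a Bernoulli shift.

\section{Statement of results}\label{sec:statement}

This section introduces the operators, gives precise statements, and describes how they are proved.

\subsection{Notation, and H\"older potentials}

Subshifts are two-sided, over a finite alphabet, with shift map $\sigma$. For $\theta\in(0,1)$ and $x\ne y$ let $d_\theta(x,y):=\theta^n$, where $n\ge0$ is the largest integer such that $x_i=y_i$ for $-n\le i<n$. We write $\lip(X,d_\theta)$ for the real Lipschitz functions on a subshift $X$. A function is \emph{H\"older} if it is Lipschitz for some $d_\theta$.

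Given $f:X\to\R$ and $x\in X$, let $V_x(n):=f(\sigma^nx)$, and define $H_x$ on $\ell^2(\Z)$ by
\[
 (H_xu)(n):=u(n+1)+u(n-1)+V_x(n)u(n).
\]
For $A:X\to\SL(2,\C)$ and $n\ge0$ let $A^n(x):=A(\sigma^{n-1}x)\cdots A(x)$ and $A^{-n}(x):=A^n(\sigma^{-n}x)^{-1}$. The \emph{Schr\"odinger cocycle} at energy $E\in\C$ is
\[
 A_E(x):=\begin{pmatrix}E-f(x)&-1\\1&0\end{pmatrix}.
\]
If $H_xu=Eu$, then $A_E^n(x)$ maps $(u(0),u(-1))$ to $(u(n),u(n-1))$. The \emph{band set} $\cO_f$ consists of the real energies having a real neighbourhood $J$ such that
\[
 \sup\{\|A_E^n(x)\|:E\in J,\ x\in X,\ n\in\Z\}<\infty .
\]
It is open. For every $x$ it lies in the spectrum of $H_x$, and $H_x$ has purely absolutely continuous spectrum in it (see (F3) below).

\subsection{Results for Sturmian subshifts}

Let $X_\alpha$ be the Sturmian subshift of irrational rotation number $\alpha\in(0,1)$. It is minimal, and has a unique invariant measure $\mu$. For continuous $f$, the spectrum $\Sigma_f$ of $H_x$ is independent of $x\in X_\alpha$. We write $L(A):=\lim_n\frac1n\int\log\|A^n\|\,d\mu$ for the Lyapunov exponent, and $L(E):=L(A_E)$.

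\begin{thmx}[\textbf{Bands and a null set}]\label{thm:A}
Let $\alpha\in(0,1)$ be irrational, and let $f:X_\alpha\to\R$ be H\"older. Then $\Sigma_f\setminus\cO_f$ has zero Lebesgue measure. Moreover, $\{E\in\Sigma_f:L(E)>0\}$ has Hausdorff dimension zero.
\end{thmx}

The next result excludes bands for a large class of functions.

\begin{thmx}[\textbf{Zero-measure spectrum}]\label{thm:B}
Let $\alpha\in(0,1)$ be irrational, and let $f\in\lip(X_\alpha,d_\theta)$ be non-constant. If $2L(E)<\log(1/\theta)$ on the convex hull of $\Sigma_f$, then $\Sigma_f$ is a Cantor set of zero Lebesgue measure. In particular, this conclusion holds:
\begin{enumerate}
\item[(i)] if $\theta\,(3+\max f-\min f)^2<1$, and hence whenever $f$ is Lipschitz for every $d_\theta$;
\item[(ii)] for $\lambda f$ in place of $f$, for all sufficiently small real $\lambda\ne0$.
\end{enumerate}
\end{thmx}

Part (i) covers locally constant functions and Gaussian tails. Both theorems are deduced from the following non-commutative form of \cite[Thm.~D]{HJXZ}.

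\begin{thmx}[\textbf{Rigidity of Lipschitz cocycles}]\label{thm:C}
Let $\alpha\in(0,1)$ be irrational, and let $A:X_\alpha\to\SL(2,\C)$ be Lipschitz for $d_\theta$, with $2L(A)<\log(1/\theta)$. Then there are $M_0,M_1\in\SL(2,\C)$ and a $d_\theta$-Lipschitz map $C:X_\alpha\to\SL(2,\C)$ such that
\begin{equation}\label{eq:conj}
 A(x)=C(\sigma x)\,M_{x_0}\,C(x)^{-1}\qquad(x\in X_\alpha).
\end{equation}
If $f\in\lip(X_\alpha,d_\theta)$, then the set
\[
 U:=\{E\in\C:2L(E)<\log(1/\theta)\}
\]
is open. For $A=A_E$, the matrices $M_0$, $M_1$ and $C(x)$ can be chosen holomorphic in $E\in U$, and real for real $E$.
\end{thmx}

\subsection{Potentials with bands}

The band set in Theorem \ref{thm:A} can be non-empty, and this needs very little of the subshift.

\begin{thmx}[\textbf{Existence of bands}]\label{thm:D}
Let $X$ be a subshift on which $\sigma$ has no fixed point, and let $\theta\in(0,1)$. Then there is a non-constant $f\in\lip(X,d_\theta)$ with $\cO_f\ne\emptyset$. If $\sigma^2$ has no fixed point either, then $f$ can be chosen so that $x\mapsto V_x$ is injective.
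\end{thmx}

Theorem \ref{thm:D} applies to every $X_\alpha$. So the condition in Theorem \ref{thm:B}(i), that $f$ be Lipschitz for every $d_\theta$, cannot be replaced by any fixed exponential rate. For shifts of finite type we obtain the converse to the theorem of Avila, Damanik \& Zhang.

\begin{corx}[\textbf{Mixing potentials}]\label{cor:E}
Let $X$ be an infinite topologically mixing shift of finite type, and let $\nu$ be the Gibbs measure of a H\"older function on $X$. There is a non-constant H\"older $f$ such that $H_x$ has non-empty absolutely continuous spectrum for $\nu$-almost every $x$ if and only if $\sigma$ has no fixed point in $X$.

In particular, there is a bounded stationary potential with an interval of purely absolutely continuous spectrum, which has exponentially decaying correlations and is isomorphic to a Bernoulli shift of positive entropy.
\end{corx}

Our last result concerns general ergodic systems, for which $V_\omega$ and $H_\omega$ are defined as above.

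\begin{thmx}[\textbf{No restriction on the dynamics}]\label{thm:F}
Let $T$ be an invertible ergodic measure-preserving transformation of a non-atomic standard probability space $(\Omega,\nu)$. There is a bounded measurable $f:\Omega\to\R$ and an open interval $J$ with the following properties. The map $\omega\mapsto V_\omega$ is an isomorphism from $(\Omega,\nu,T)$ onto the shift equipped with the law of $V_\omega$. For almost every $\omega$, the spectrum of $H_\omega$ contains $J$ and is purely absolutely continuous there.
\end{thmx}

\begin{rem}
Kotani theory shows that a potential with absolutely continuous spectrum is determined by its past. This is consistent with positive entropy, because the values of the potential are real numbers whose small digits can record the future. Our examples have large oscillation, and we make no claim about their spectral type outside the band that we construct.
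\end{rem}

\subsection{The proof strategy}

As in \cite{HJXZ}, the starting point is that the number of Sturmian words grows linearly, while the variation of a Lipschitz function on cylinders decays exponentially. A Sturmian subshift is an interval cut along an orbit of the rotation, and it follows that a H\"older map which has no jump at the cuts is constant. To prove Theorem \ref{thm:C}, we remove the jumps of $A$ by a conjugacy. The jumps of the conjugacy are stable and unstable holonomies in the sense of Bonatti, G\'omez-Mont \& Viana \cite{BGV}. They are assembled into an ordered product, in the manner of Bonahon's shear maps \cite{Bon}.

After the conjugacy, one Weyl direction depends only on the future and the other only on the past. This restores the setting of Kotani's argument \cite{Kot}. If $L$ vanishes on a set of positive measure, both directions have no jumps and so are constant, which forces $M_0$ and $M_1$ to commute. Energies with $L>0$ are handled by counting approximate eigenvalues. Together these give Theorem \ref{thm:A}. Under the hypothesis of Theorem \ref{thm:B}, commutation spreads to the whole spectrum, and the potential would be almost periodic.

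Commutation on a small set of energies, far from the rest of the spectrum, is not excluded by this argument, and Theorem \ref{thm:D} realises it. We separate potential wells by high barriers, so that near $E=0$ the operator is close to a rescaled free Laplacian on the wells. We then solve a cohomological equation for an invariant complex line. There are just two real obstructions per well, and they are cancelled by adjusting the well and an adjacent barrier. The result is similar in spirit to the soliton gases of \cite{DZZ}, though we use no integrability.

\subsection{Organisation of the paper}
Section \ref{sec:prelim} collects what we need about Sturmian subshifts and spectral theory. Theorem \ref{thm:C} is proved in Section \ref{sec:rigidity}. Section \ref{sec:positive} treats energies with positive exponent, and Section \ref{sec:zero} completes the proofs of Theorems \ref{thm:A} and \ref{thm:B}. Section \ref{sec:bands} contains the construction, and the proofs of Theorems \ref{thm:D} and \ref{thm:F} and Corollary \ref{cor:E}.

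\section{Preliminaries}\label{sec:prelim}

Here we describe the order structure of $X_\alpha$, and list the published results that will be used. The letter $K$ denotes positive constants, which may change from line to line.

\subsection{Gaps in a Sturmian subshift}

For $t\in\R$ and $i\in\Z$ let
\[
 \mathbf b(t)_i:=\lfloor t+(i+1)\alpha\rfloor-\lfloor t+i\alpha\rfloor ,
\]
and let $\mathbf b^\pm(t)$ be the one-sided limits of $\mathbf b$ at $t$. Then $X_\alpha=\{\mathbf b^\pm(t):t\in\R\}$, we have $\sigma\mathbf b^\pm(t)=\mathbf b^\pm(t+\alpha)$, and $\mu$ is the image of Lebesgue measure on $[0,1)$ (see e.g.~\cite[Ch.~2]{Lot}). Summing the digits gives
\begin{equation}\label{eq:balance}
 |x_0+\dots+x_{n-1}-n\alpha|\le1\qquad(x\in X_\alpha,\ n\ge0).
\end{equation}

The two limits differ only when $t$ is congruent modulo $1$ to one of the points $c_j:=\{-j\alpha\}$, $j\in\Z$. Put $x_j^\pm:=\mathbf b^\pm(c_j)$. These two sequences differ exactly at the indices $j-1$ and $j$, and
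\begin{equation}\label{eq:gaps}
 \sigma x_j^\pm=x_{j-1}^\pm\quad(j\in\Z),\qquad d_\theta(x_j^-,x_j^+)=\theta^{|j|-1}\quad(j\ne0).
\end{equation}
For $j\ne0$ we call $(x_j^-,x_j^+)$ the \emph{$j$th gap}. Its two points agree at all negative indices if $j\ge1$, and at all non-negative indices if $j\le-1$.

Order $X_\alpha$ by the parameter $t\in[0,1]$, with least element $x_0^+$, greatest element $x_0^-$, and $x_j^-<x_j^+$ for $j\ne0$. A \emph{cylinder of level $n$} is a non-empty subset of $X_\alpha$ obtained by fixing the coordinates $-n\le i<n$. For $t\in[0,1)$, fixing these coordinates amounts to fixing the integers $\lfloor t+j\alpha\rfloor$, $|j|\le n$. So there are $2n+1$ cylinders of level $n$. They are order intervals, corresponding to the arcs into which the points $c_j$, $|j|\le n$, divide the circle. Consecutive cylinders are separated by a gap with $|j|\le n$. The sets $[0]:=\{x_0=0\}$ and $[1]:=\{x_0=1\}$ are order intervals separated by the gap $j=1$.

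\begin{lem}\label{lem:jump}
Let $g$ be a H\"older map from $X_\alpha$ to a metric space. If $g(x_j^-)=g(x_j^+)$ for all $j\notin\{0,1\}$, then $g$ is constant on $[0]$ and on $[1]$. If this equality also holds for $j=1$, then $g$ is constant.
\end{lem}

\begin{proof}
For some $\theta\in(0,1)$, the image of each cylinder of level $n$ has diameter at most $K\theta^n$. The set in question is a union of at most $2n+1$ consecutive cylinders of level $n\ge1$, and the images of consecutive ones intersect. So its image has diameter at most $(2n+1)K\theta^n$, which tends to zero.
\end{proof}

\subsection{Spectral theory}

Let $f:X_\alpha\to\R$ be continuous, and put $\cZ:=\{E\in\C:L(E)=0\}$. We use the following facts; \cite{DF} is a general reference.

\begin{enumerate}
\item[(F1)] For continuous $A:X_\alpha\to\SL(2,\C)$ we have $L(A)=\inf_{n\ge1}\frac1n\log\max_x\|A^n(x)\|$ \cite{Fur}. So if $\kappa>e^{L(A)}$, there is $K$ such that $\|\tilde A^n(x)\|\le K\kappa^{|n|}$ for all $x$ and $n$, and all $\tilde A$ sufficiently close to $A$ in the uniform norm.

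\item[(F2)] The set $\Sigma_f$ has no isolated points. An energy $E$ belongs to $\Sigma_f$ if and only if $H_xu=Eu$ has a non-zero bounded solution for some $x$. If $E\in\C\setminus\Sigma_f$, then $A_E$ is uniformly hyperbolic \cite{Joh}. That is, there are distinct invariant lines $s_\pm(x,E)$ and constants $K,c>0$ with $\|A_E^{\pm n}(x)v\|\le Ke^{-cn}\|v\|$ for $v\in s_\pm(x,E)$ and $n\ge0$. In particular $\cZ\subseteq\Sigma_f$.

\item[(F3)] Consider any bounded potential. If all solutions of the eigenvalue equation are bounded for every energy in an open interval $J$, then $J$ lies in the spectrum, and the spectrum is purely absolutely continuous in $J$ \cite{GP,Sim}.

\item[(F4)] For $\im E>0$ the line $s_\pm(x,E)$ is spanned by $(m_\pm(x,E),1)$. The functions $m_\pm(x,\cdot)$ are holomorphic, with finite non-tangential limits at almost every real energy. For every $x\in X_\alpha$, the operator $H_x$ is \emph{reflectionless} on $\cZ$, meaning that
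\[
 m_+(x,E+i0)=\overline{m_-(x,E+i0)}\qquad\text{for almost every }E\in\cZ .
\]
This is Kotani's theorem, in the form valid on the whole support of $\mu$ \cite{Kot,Rem}.

\item[(F5)] If the spectrum of a discrete Schr\"odinger operator is a finite union of non-degenerate compact intervals, and the operator is reflectionless on its spectrum, then its potential is almost periodic \cite{SY}.
\end{enumerate}

\section{Lipschitz cocycles over a Sturmian subshift}\label{sec:rigidity}

This section is devoted to Theorem \ref{thm:C}. Recall that $\|G^{-1}\|=\|G\|$ for $G\in\SL(2,\C)$.

\begin{proof}[Proof of Theorem \ref{thm:C}]
By (F1) there is $\kappa$ with $\kappa^2\theta<1$ and $\|A^n(x)\|\le K\kappa^{|n|}$ for all $x$ and $n$.

\emph{Step 1: holonomies across gaps.}
Define
\[
 \Gamma_j:=\lim_{n\to+\infty}A^n(x_j^+)^{-1}A^n(x_j^-)\quad(j\le-1),\qquad
 \Gamma_j:=\lim_{n\to-\infty}A^n(x_j^+)^{-1}A^n(x_j^-)\quad(j\ge1).
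\]
For $j\le-1$ and $n\ge0$, the difference between the terms of index $n+1$ and $n$ is
\[
 A^n(x_j^+)^{-1}\bigl(A(x_{j-n}^+)^{-1}A(x_{j-n}^-)-I\bigr)A^n(x_j^-).
\]
For $j\ge1$ and $n\ge0$, the difference between the terms of index $-n-1$ and $-n$ is
\[
 A^{-n}(x_j^+)^{-1}\bigl(A(x_{j+n+1}^+)A(x_{j+n+1}^-)^{-1}-I\bigr)A^{-n}(x_j^-).
\]
By \eqref{eq:gaps}, both have norm at most $K\kappa^{2n}\theta^{|j|+n}$. So the limits exist in $\SL(2,\C)$, and
\begin{equation}\label{eq:hol}
 \|\Gamma_j-I\|\le K\theta^{|j|}.
\end{equation}
If $j\notin\{0,1\}$, then $j$ and $j-1$ are non-zero and have the same sign. The identity $A^{n+1}(x)=A^n(\sigma x)A(x)$ therefore gives
\begin{equation}\label{eq:equiv}
 A(x_j^+)\,\Gamma_j=\Gamma_{j-1}\,A(x_j^-)\qquad(j\notin\{0,1\}).
\end{equation}

\emph{Step 2: the conjugacy.}
Let $C_n(x)$ be the product of those $\Gamma_j$ with $0<|j|\le n$ and $x_j^+\le x$, arranged so that higher gaps stand further to the left. By \eqref{eq:hol}, any product of distinct $\Gamma_j$ has norm at most $\prod_{j\ne0}(1+K\theta^{|j|})<\infty$. Passing from $C_n$ to $C_{n+1}$ inserts at most two factors, so $\|C_{n+1}(x)-C_n(x)\|\le K\theta^n$.

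Thus $C_n$ converges to a map $C:X_\alpha\to\SL(2,\C)$, with $\|C(x)-C_n(x)\|\le K\theta^n$. Since $C_n$ is constant on cylinders of level $n$, the map $C$ is $d_\theta$-Lipschitz. For $n\ge|j|>0$ we have $C_n(x_j^+)=\Gamma_jC_n(x_j^-)$, and hence
\begin{equation}\label{eq:Cjump}
 C(x_j^+)=\Gamma_j\,C(x_j^-)\qquad(j\ne0).
\end{equation}

\emph{Step 3: the conjugated cocycle.}
The map $B(x):=C(\sigma x)^{-1}A(x)C(x)$ is Lipschitz. For $j\notin\{0,1\}$, equations \eqref{eq:equiv} and \eqref{eq:Cjump} give
\[
 B(x_j^+)=C(x_{j-1}^-)^{-1}\,\Gamma_{j-1}^{-1}A(x_j^+)\Gamma_j\,C(x_j^-)=B(x_j^-).
\]
By Lemma \ref{lem:jump}, $B$ takes a single value $M_0$ on $[0]$ and a single value $M_1$ on $[1]$. This proves \eqref{eq:conj}.

\emph{Step 4: dependence on the energy.}
By (F1), the set $U$ is open, and for $A=A_E$ all the estimates above are locally uniform in $E\in U$. The entries of $\Gamma_j$, $C(x)$, $M_0$ and $M_1$ are therefore locally uniform limits of polynomials in $E$ with real coefficients.
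\end{proof}

\section{Energies with positive exponent}\label{sec:positive}

Theorem \ref{thm:C} says nothing when $L(E)$ is large. The following counting argument deals with all energies at which $L(E)>0$.

\begin{prop}\label{prop:positive}
If $f\in\lip(X_\alpha,d_\theta)$, then $\Sigma_f\setminus\cZ$ has Hausdorff dimension zero.
\end{prop}

\begin{proof}
For $q\ge1$, choose one point $y$ in each cylinder of level $3q$. Let $F_q$ be the set of eigenvalues of the restrictions of these operators $H_y$ to all intervals $[a,b)$ with $-2q\le a<0<b\le2q$. Then $F_q$ has $O(q^4)$ elements. For $c>0$, the set of energies lying within $e^{-cq}$ of $F_q$ for infinitely many $q$ has Hausdorff dimension zero, since $\sum_qq^4e^{-scq}<\infty$ for all $s>0$. It suffices to show that each $E\in\Sigma_f\setminus\cZ$ lies in one of these sets.

Fix such an $E$, and write $A:=A_E$ and $L:=L(E)>0$. Choose an integer $R\ge1$ with $\theta^R\max_x\|A(x)\|<1$. Let $q$ be a large denominator of a continued fraction convergent of $\alpha$, and put
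\[
 n:=2\Bigl\lfloor\frac q{40(R+1)}\Bigr\rfloor,\qquad N:=(R+1)n\le\frac q{20}.
\]

\emph{Step 1: every orbit soon meets a hyperbolic block.}
By Kingman's theorem, the set where $\|A^n\|\ge e^{0.9Ln}$ has measure greater than $1/2$ when $q$ is large. The cylinders of level $N$ whose arcs are shorter than $3/q$ have total measure at most $3(2N+1)/q<1/2$. So this set meets a cylinder $Y$ of level $N$ whose arc has length at least $3/q$.

For $x,y\in Y$ and $0\le i<n$ we have $d_\theta(\sigma^ix,\sigma^iy)\le\theta^{Rn}$. By the choice of $R$, it follows that $\|A^n(x)-A^n(y)\|\le1$ for large $q$. Hence $\|A^n\|\ge\frac12e^{0.9Ln}$ throughout $Y$. Since $|\alpha-p/q|<q^{-2}$ for some $p$ coprime to $q$, any $q$ consecutive points of an orbit of the rotation meet the interior of the arc of $Y$. So any $q$ consecutive points of an orbit of $\sigma$ meet $Y$.

\emph{Step 2: a bounded solution is small in the middle of such a block.}
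If $G=G_2G_1$ with $G_1,G_2\in\SL(2,\C)$, then every vector $v$ satisfies
\begin{equation}\label{eq:svd}
 \|G_1v\|\le\frac{\|G_1\|\,\|Gv\|+\|G_2\|\,\|v\|}{\|G\|}.
\end{equation}
Indeed, write $v=\beta e+\beta'e'$, where $e,e'$ are orthonormal singular vectors with $\|Ge\|=\|G\|$ and $\|Ge'\|=\|G\|^{-1}$. Then $|\beta|\le\|Gv\|/\|G\|$, $|\beta'|\le\|v\|$, and $\|G_1e'\|=\|G_2^{-1}Ge'\|\le\|G_2\|/\|G\|$.

By (F2), after shifting and rescaling, there are $x\in X_\alpha$ and a solution of $H_xu=Eu$ with $\sup|u|\le1$ and $|u(0)|\ge1/2$. By Step 1 there are $i_+\in[1,q]$ and $i_-\in[-n-q,-n-1]$ with $\sigma^{i_\pm}x\in Y$. Put $a:=i_-+n/2$ and $b:=i_++n/2$, so that $-2q\le a<0<b\le2q$. By (F1), $\|A^{n/2}\|\le Ke^{0.55Ln}$ on $X_\alpha$. Applying \eqref{eq:svd} to the two halves of $A^n(\sigma^{i_\pm}x)$ gives
\[
 |u(a-1)|+|u(b)|\le Ke^{-0.35Ln}.
\]

\emph{Step 3: approximate eigenvalues.}
The restriction of $u$ to $[a,b)$ has norm at least $1/2$. So $E$ is within $Ke^{-0.35Ln}$ of an eigenvalue of the restriction of $H_x$ to $[a,b)$. Replacing $x$ by the chosen point of its cylinder of level $3q$ changes this restriction by at most $K\theta^q$ in norm. As $n/q$ is bounded below, there is $c=c(E)>0$ such that $E$ is within $e^{-cq}$ of $F_q$ for all large denominators $q$.
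\end{proof}

\section{Energies with zero exponent}\label{sec:zero}

We now prove Theorems \ref{thm:A} and \ref{thm:B}. Fix $f\in\lip(X_\alpha,d_\theta)$, and let $U$, $M_0(E)$, $M_1(E)$ and $C(x,E)$ be given by Theorem \ref{thm:C}. Note that $\cZ\subseteq U$. We write $B_E(x):=M_{x_0}(E)$.

\subsection{A commutation criterion}

The first lemma takes the place of Kotani's theorem on potentials with finitely many values.

\begin{lem}\label{lem:commute}
Let $U'$ be a connected component of $U$ such that $\cZ\cap U'$ has positive Lebesgue measure in $\R$. Then $M_0(E)$ and $M_1(E)$ commute for all $E\in U'$.
\end{lem}

\begin{proof}
Choose an open disc $D\subseteq U'$, centred on $\R$, which meets $\cZ$ in a set of positive measure. Let $D_+$ be its upper half. For $E\in D_+$, consider the $B_E$-invariant lines
\[
 \hat s_\pm(x,E):=C(x,E)^{-1}s_\pm(x,E).
\]
Suppose that $x_i=y_i$ for $0\le i<n$, and let $v$ and $v'$ be unit vectors in $\hat s_+(x,E)$ and $\hat s_+(y,E)$. Then $B_E^n(x)=B_E^n(y)$, so (F2) gives
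\[
 |\det(v,v')|=|\det(B_E^n(x)v,B_E^n(y)v')|\le Ke^{-2cn}.
\]
The left-hand side is a metric on the projective line. Hence $\hat s_+(\cdot,E)$ is H\"older, and depends only on the coordinates of non-negative index. In the same way, $\hat s_-(\cdot,E)$ is H\"older and depends only on the coordinates of negative index.

Let $j\ge1$. Then $\hat s_-(x_j^-,E)=\hat s_-(x_j^+,E)$ for all $E\in D_+$. The matrices $C(x,E)$ are holomorphic in $D$ and real on $D\cap\R$. Taking boundary values and complex conjugates, we see from (F4) that the holomorphic function
\[
 E\longmapsto\det\left(C(x_j^-,E)^{-1}\binom{m_+(x_j^-,E)}1,\ C(x_j^+,E)^{-1}\binom{m_+(x_j^+,E)}1\right)
\]
on $D_+$ has non-tangential limit zero almost everywhere on $\cZ\cap D$. By the Luzin--Privalov uniqueness theorem it vanishes identically. So $\hat s_+(x_j^-,E)=\hat s_+(x_j^+,E)$ for $j\ge1$. The same holds for $j\le-1$, because the two points then agree at all non-negative indices.

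By Lemma \ref{lem:jump}, $\hat s_+(\cdot,E)$ is constant for each $E\in D_+$. Exchanging the roles of past and future, so is $\hat s_-(\cdot,E)$. These two distinct lines are invariant under both $M_0(E)$ and $M_1(E)$. So the matrices commute on $D_+$, and hence on $U'$ by analytic continuation.
\end{proof}

The second lemma describes the spectrum when the matrices commute.

\begin{lem}\label{lem:bands}
Let $U'$ be a component of $U$ on which $M_0$ and $M_1$ commute. Then
\begin{equation}\label{eq:traces}
 \Sigma_f\cap U'=\cZ\cap U'=\{E\in U'\cap\R:|\tr M_0(E)|\le2,\ |\tr M_1(E)|\le2\},
\end{equation}
and all but countably many points of this set belong to $\cO_f$.
\end{lem}

\begin{proof}
Products of two commuting matrices of spectral radius one grow at most polynomially. So the right-hand set in \eqref{eq:traces} lies in $\cZ$, which lies in $\Sigma_f$.

Conversely, let $E_0\in U'$ be real, with $|\tr M_i(E_0)|>2$ for some $i$. On a small disc about $E_0$, both matrices are diagonal in a common holomorphic basis, which is real for real $E$. Their first diagonal entries are $\pm e^{\eta_0(E)}$ and $\pm e^{\eta_1(E)}$, where $\eta_0,\eta_1$ are holomorphic and real on $\R$. Put $\eta:=(1-\alpha)\eta_0+\alpha\eta_1$. By \eqref{eq:balance}, the diagonal entries of $B_E^n(x)$ have moduli $\exp(\pm n\operatorname{Re}\eta(E)+O(1))$, for $n\in\Z$.

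Thus $L=|\operatorname{Re}\eta|$ on the disc. Since $L>0$ off the real axis, $\eta$ is not identically zero. At a real energy with $\eta(E)\ne0$ there is no non-zero bounded solution, so $E\notin\Sigma_f$ by (F2). Hence $\Sigma_f$ meets the disc in a discrete set. As $\Sigma_f$ has no isolated points, $E_0\notin\Sigma_f$. This proves \eqref{eq:traces}.

Finally, the two functions $(\tr M_i)^2-4$ cannot both vanish identically on $U'$, for then $L$ would vanish at non-real energies. Fix $i$ for which the zero set is countable, and let $E_0\in\Sigma_f\cap U'$ lie outside it. For real $E$ near $E_0$, the matrix $M_i(E)$ is elliptic, and is conjugated to a rotation by a real matrix depending continuously on $E$. The other matrix is real and commutes with $M_i(E)$, so the same conjugacy makes it a rotation. By \eqref{eq:conj}, $E_0\in\cO_f$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}

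It remains to combine these lemmas with Proposition \ref{prop:positive}.

\begin{proof}[Proof of Theorem \ref{thm:A}]
The open set $U$ contains $\cZ$ and has countably many components. By Lemmas \ref{lem:commute} and \ref{lem:bands}, each component meets $\cZ\setminus\cO_f$ in a null set. The set $\Sigma_f\setminus\cZ$ has Hausdorff dimension zero by Proposition \ref{prop:positive}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By hypothesis, the convex hull of $\Sigma_f$ is a compact interval contained in one component $U'$ of $U$. Suppose that $\Sigma_f$ has positive measure. Then so does $\cZ$, by Proposition \ref{prop:positive}, and Lemmas \ref{lem:commute} and \ref{lem:bands} give \eqref{eq:traces}. The traces are holomorphic near the convex hull, and $\Sigma_f$ has no isolated points. So $\Sigma_f=\cZ$ is a finite union of non-degenerate compact intervals.

By (F4) and (F5), every $V_x$ is almost periodic. In particular, the sequence
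\[
 V_{x_0^+}(n)-V_{x_0^-}(n)=f(x_{-n}^+)-f(x_{-n}^-)
\]
is almost periodic. It tends to zero as $|n|\to\infty$ by \eqref{eq:gaps}, so it vanishes identically. Lemma \ref{lem:jump} now shows that $f$ is constant, a contradiction. Hence $\Sigma_f$ is a null set, and being compact without isolated points, it is a Cantor set.

For (i), note that $\Sigma_f\subseteq[\min f-2,\max f+2]$, and that $\|A_E(x)\|\le3+\max f-\min f$ on this interval. For (ii), choose $n$ with $(2n+2)^2<\theta^{-n}$. For the zero potential, $\|A_E^n\|\le2n+2$ on $[-2,2]$. By continuity, for small $\lambda$ the cocycle of $\lambda f$ satisfies $\max_x\|A_E^n(x)\|^2<\theta^{-n}$ whenever $E$ is real and $|E|\le2+|\lambda|\max|f|$. The hypothesis follows from (F1).
\end{proof}

\section{The construction of bands}\label{sec:bands}

In this section we construct a family of potentials sharing a common band, and deduce Theorems \ref{thm:D} and \ref{thm:F} and Corollary \ref{cor:E}.

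A \emph{pattern} is a pair $(P,s)$, where $P\subseteq\Z$ is unbounded above and below, consecutive elements of $P$ differ by $2$, $3$, $4$ or $5$, and $s:P\to[0,1]$ is any function.

\begin{prop}\label{prop:construction}
Let $\theta\in(0,1)$. There are $\tau>0$ and a Borel map $(P,s)\mapsto V$ from patterns to real potentials, commuting with translations, such that:
\begin{enumerate}
\item[(i)] the potentials are uniformly bounded, and their transfer matrices over all intervals of $\Z$ are bounded uniformly in the pattern and in $E\in[-\tau,\tau]$;
\item[(ii)] if two patterns agree on $[-n,n]$, their potentials at $0$ differ by at most $K\theta^n$;
\item[(iii)] $|V|\le1$ on $P$ and $V>2$ off $P$, and $V$ determines $s(p)$ whenever the element of $P$ preceding $p$ is at most $p-3$.
\end{enumerate}
\end{prop}

Put $\vartheta:=\theta^5$, and fix $\rho\ge2$ with $\rho^2\vartheta>1$. The number $\tau\in(0,1)$ will be taken sufficiently small. Until it is fixed, all constants depend only on $\theta$ and $\rho$.

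\subsection{Wells and barriers}

Enumerate $P=\{p_k\}_{k\in\Z}$ in increasing order, with $p_0\le0<p_1$. We call $p_k$ the $k$th \emph{well}. The $k$th \emph{barrier} consists of the $r_k:=p_k-p_{k-1}-1\in\{1,2,3,4\}$ sites between $p_{k-1}$ and $p_k$, and we put $s_k:=s(p_k)$. The potential will depend on two real sequences $(b_k)$ and $(\gamma_k)$, of modulus at most $1/4$, to be chosen later.

On the $k$th barrier, dropping the index $k$, let the potential take the successive values
\[
 a_1:=\tau^{-1/r}(1+s)^{1-r}(1+\gamma)^{-1/2},\qquad a_2=\dots=a_r:=\tau^{-1/r}(1+s).
\]
Even for complex $\gamma$ with $|\gamma|\le1/2$, these satisfy
\begin{equation}\label{eq:heights}
 |a_i|\ge\tfrac1{10}\tau^{-1/4},\qquad a_1\cdots a_r=\tau^{-1}(1+\gamma)^{-1/2}.
\end{equation}
Let $W_k$ be the restriction of the operator to this barrier, and let $G^k(E):=(W_k-E)^{-1}$. We write $G^k_{11}$, $G^k_{1r}$ and $G^k_{rr}$ for the corner entries of this symmetric matrix, and put
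\[
 h_k(E):=-G^k_{1r}(E)=\frac{(-1)^{r_k}}{\det(W_k-E)}.
\]
At the $k$th well, let the potential be
\[
 V(p_k):=G^k_{rr}(0)+G^{k+1}_{11}(0)+\tau b_k .
\]

Write $E=\tau z$, and define $D_k(z)$ and $Q_k(z)$ by
\begin{align*}
 \tau D_k(z)&=G^k_{rr}(\tau z)-G^k_{rr}(0)+G^{k+1}_{11}(\tau z)-G^{k+1}_{11}(0),\\
 h_k(\tau z)^2&=\tau^2(1+\gamma_k)(1+Q_k(z)).
\end{align*}
The function $Q_k$ depends only on $(r_k,s_k,\gamma_k)$, and $D_k$ only on these data for the indices $k$ and $k+1$.

For small $\tau$, both functions are holomorphic on the polydisc $|z|\le4\rho$, $|\gamma_k|,|\gamma_{k+1}|\le1/2$, and satisfy there
\begin{equation}\label{eq:small}
 |D_k|+|Q_k|\le K\tau^{1/2}.
\end{equation}
Indeed, \eqref{eq:heights} gives $\|G^k(\tau z)\|\le K\tau^{1/4}$. The bound for $D_k$ then follows from the resolvent identity $G^k(\tau z)-G^k(0)=\tau z\,G^k(\tau z)G^k(0)$. The bound for $Q_k$ follows from the expansion $\det(W_k-\tau z)=a_1\cdots a_r\,(1+O(\tau^{1/2}))$.

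A sequence $u$ with $y_k:=u(p_k)$ solves the eigenvalue equation at the sites of the $k$th barrier if and only if its restriction to that barrier is $-G^k(E)(y_{k-1}e_1+y_ke_r)$, where $e_1,\dots,e_r$ is the standard basis. In that case
\begin{equation}\label{eq:edges}
 u(p_k-1)=h_ky_{k-1}-G^k_{rr}y_k,\qquad u(p_{k-1}+1)=h_ky_k-G^k_{11}y_{k-1}.
\end{equation}
The equation at the $k$th well then becomes
\begin{equation}\label{eq:reduced}
 h_{k+1}y_{k+1}+h_ky_{k-1}=\tau\,(z-b_k+D_k)\,y_k .
\end{equation}
In terms of the ratios $m_k:=h_ky_k/(\tau y_{k-1})$, this is the Riccati equation
\begin{equation}\label{eq:riccati}
 m_{k+1}=z-b_k+D_k(z)-\frac{(1+\gamma_k)(1+Q_k(z))}{m_k}.
\end{equation}
If $b_k$, $\gamma_k$, $D_k$ and $Q_k$ all vanished, then $m_k=\zeta$ would be a solution for $z=\zeta+\zeta^{-1}$. We shall choose $b_k$ and $\gamma_k$ so that a nearby solution exists for all $\zeta$ on the unit circle at once.

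\subsection{The cohomological equation}

Let $\cA$ be the Banach algebra of Laurent series $\varphi=\sum_j\varphi_j\zeta^j$ with real coefficients and finite norm
\[
 \|\varphi\|:=\sum_{j\in\Z}|\varphi_j|\rho^{|j|}.
\]
For a triple $\xi_k=(\varphi_k,b_k,\gamma_k)\in\cA\times\R\times\R$, put $|\xi_k|:=\max(\|\varphi_k\|,|b_k|,|\gamma_k|)$. The next lemma solves the linearisation of \eqref{eq:riccati}.

\begin{lem}\label{lem:linear}
There is a linear map $\cT$, commuting with shifts of the index $k$, which sends each bounded sequence $g=(g_k)_{k\in\Z}$ in $\cA$ to a sequence $\xi=(\varphi_k,b_k,\gamma_k)_{k\in\Z}$ satisfying
\begin{equation}\label{eq:linear}
 \varphi_{k+1}-\zeta^{-2}\varphi_k+b_k+\gamma_k\zeta^{-1}=g_k
\end{equation}
and
\begin{equation}\label{eq:decay}
 |\xi_k|\le\rho^2\sum_{l\in\Z}\rho^{-2|k-l|}\,\|g_l\| .
\end{equation}
\end{lem}

\begin{proof}
Write $g_{k,j}$ and $\varphi_{k,j}$ for the coefficients of $\zeta^j$. Define
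\[
 \varphi_{k,j}:=\sum_{i\ge0}g_{k-1-i,\,j+2i}\quad(j\ge1),\qquad
 \varphi_{k,j}:=-\sum_{i\ge0}g_{k+i,\,j-2-2i}\quad(j\le0),
\]
and
\[
 b_k:=\sum_{i\in\Z}g_{k-i,\,2i},\qquad \gamma_k:=\sum_{i\in\Z}g_{k-i,\,2i-1}.
\]
The coefficient of $\zeta^j$ in $\varphi_{k+1}-\zeta^{-2}\varphi_k$ is $\varphi_{k+1,j}-\varphi_{k,j+2}$. For $j\ge1$ and for $j\le-2$ this telescopes to $g_{k,j}$. For $j=0$ it equals $g_{k,0}-b_k$, and for $j=-1$ it equals $g_{k,-1}-\gamma_k$. This proves \eqref{eq:linear}.

For $i\ge0$, the term $g_{k-1-i}$ contributes at most $\rho^{-2i}\|g_{k-1-i}\|$ to $\|\varphi_k\|$, and the term $g_{k+i}$ contributes at most $\rho^{-2i-2}\|g_{k+i}\|$. For $i\in\Z$, the term $g_{k-i}$ contributes at most $\rho^{1-2|i|}\|g_{k-i}\|$ to each of $|b_k|$ and $|\gamma_k|$. This proves \eqref{eq:decay}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:construction}}

We solve \eqref{eq:riccati} in $\cA$ by a contraction argument, and then evaluate on the unit circle.

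\begin{proof}[Proof of Proposition \ref{prop:construction}]
\emph{Step 1: the fixed point.}
The element $z:=\zeta+\zeta^{-1}$ of $\cA$ has norm $2\rho$. By \eqref{eq:small} and Cauchy's estimates, the Taylor series of $D_k$ and $Q_k$ in $z$ define elements of $\cA$ of norm at most $K\tau^{1/2}$. These elements are $K\tau^{1/2}$-Lipschitz functions of $\gamma_k,\gamma_{k+1}\in[-1/4,1/4]$.

Let $0<\delta\le1/(2\rho)$, and let $\mathcal B$ be the set of sequences $\xi$ with $\sup_k|\xi_k|\le\delta$. For $\xi\in\mathcal B$, the element $m_k:=\zeta+\varphi_k$ is invertible in $\cA$, and
\[
 m_k^{-1}=\zeta^{-1}-\zeta^{-2}\varphi_k+\zeta^{-2}\varphi_k^2\,m_k^{-1}.
\]
So \eqref{eq:riccati} is equivalent to \eqref{eq:linear} with $g_k=N_k(\xi)$, where
\[
 N_k(\xi):=D_k-\zeta^{-2}\varphi_k^2\,m_k^{-1}-\gamma_k(m_k^{-1}-\zeta^{-1})-(1+\gamma_k)Q_k\,m_k^{-1}.
\]
The two middle terms vanish to second order at $\xi_k=0$. Hence there is a constant $K_1$ such that, if $\tau^{1/2}\le\delta^2$, then for all $\xi,\xi'\in\mathcal B$,
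\begin{equation}\label{eq:N}
 \|N_k(\xi)\|\le K_1\delta^2,\qquad
 \|N_k(\xi)-N_k(\xi')\|\le K_1\delta\max_{l\in\{k,k+1\}}|\xi_l-\xi'_l| .
\end{equation}

Call $w=(w_k)$ a \emph{weight} if $0<\inf w\le\sup w\le1$ and $w_l\le\vartheta^{-|k-l|}w_k$ for all $k,l$. Let $\|\xi\|_w:=\sup_k|\xi_k|/w_k$, and similarly for sequences in $\cA$. By \eqref{eq:decay}, the norm of $\cT$ with respect to any weight is at most
\[
 K_2:=\rho^2\sum_{i\in\Z}(\rho^2\vartheta)^{-|i|}<\infty .
\]
Fix $\delta$ so small that $K_1K_2\delta\le\vartheta/2$. Then fix $\tau\le\delta^4$ so small that \eqref{eq:small} holds, the barrier values exceed $2$, and $|V|\le1$ at the wells.

By \eqref{eq:N}, the map $\cT\circ N$ sends $\mathcal B$ into itself and contracts every $\|\cdot\|_w$ by a factor at most $1/2$. Its unique fixed point $\xi\in\mathcal B$ supplies the sequences $(b_k)$ and $(\gamma_k)$, and so defines $V$. By uniqueness, the construction commutes with translations. It is Borel, since $\xi$ is the limit of the iterates of $0$.

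The potentials are uniformly bounded, and (iii) holds: $V$ determines $P$, and if $r_k\ge2$ then $s_k=\tau^{1/r_k}V(p_k-1)-1$. From now on, constants may depend on $\tau$.

\emph{Step 2: locality.}
Suppose that two patterns have the same $(r_k,s_k)$ for $|k|\le n$. Let $N,N'$ be the corresponding maps, with fixed points $\xi,\xi'$. Then $N_k=N_k'$ for $|k|<n$. For the weight $w_k:=\min(1,\vartheta^{n-|k|})$, it follows from \eqref{eq:N} that
\[
 \|\xi-\xi'\|_w\le\tfrac12\|\xi-\xi'\|_w+K_2\|N(\xi')-N'(\xi')\|_w
 \le\tfrac12\|\xi-\xi'\|_w+2K_1K_2\delta^2 .
\]
So $|\xi_k-\xi_k'|\le K\vartheta^n$ for $k=0,1$. The value $V(0)$ is a uniformly Lipschitz function of $b_0$, $\gamma_0$ and $\gamma_1$. Patterns that agree on $[-5n-9,5n+9]$ have the same $p_0$, and the same $(r_k,s_k)$ for $|k|\le n$. As $\vartheta=\theta^5$, this proves (ii).

\emph{Step 3: bounded solutions.}
Let $E\in[-\tau,\tau]$, and write $E=\tau(\zeta+\zeta^{-1})$ with $|\zeta|=1$ and $\im\zeta\ge\sqrt3/2$. Evaluation at $\zeta$ is an algebra homomorphism on $\cA$ of norm one. So the numbers $m_k=\zeta+\varphi_k(\zeta)$ satisfy \eqref{eq:riccati}, and since $\delta\le1/4$,
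\[
 \tfrac12\le\im m_k\le2\qquad(k\in\Z).
\]
Define $y_k$ by $y_0:=1$ and $h_ky_k=\tau m_ky_{k-1}$. Then \eqref{eq:reduced} holds, so $(y_k)$ extends across the barriers to a solution $u$ of the eigenvalue equation.

Since $V$ and $E$ are real, the quantity $\im\bigl(u(n)\overline{u(n-1)}\bigr)$ does not depend on $n$. At $n=p_k$, by \eqref{eq:edges}, it equals
\[
 h_k\im\bigl(y_k\overline{y_{k-1}}\bigr)=\tau\,|y_{k-1}|^2\,\im m_k .
\]
Taking $k=1$ shows that this constant lies in $[\tau/2,2\tau]$. Hence $|y_k|\le2$ for all $k$, and so $|u|\le K$ on $\Z$.

The matrix
\[
 S_n:=\begin{pmatrix}u(n)&\overline{u(n)}\\u(n-1)&\overline{u(n-1)}\end{pmatrix}
\]
is therefore uniformly bounded, with $|\det S_n|\ge\tau$. The transfer matrix from $n$ to $n'$ is $S_{n'}S_n^{-1}$, which proves (i).
\end{proof}

\subsection{Proofs of Theorems \ref{thm:D} and \ref{thm:F}, and Corollary \ref{cor:E}}

In each case it suffices to associate a pattern to each point, in a way that commutes with the dynamics.

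\begin{proof}[Proof of Theorem \ref{thm:D}]
Let $m:=3$ if $\sigma^2$ has no fixed point in $X$, and $m:=2$ otherwise. By Krieger's marker lemma \cite[Lem.~10.1.8]{LM}, there is a clopen set $F\subseteq X$ such that $F\cap\sigma^iF=\emptyset$ for $0<i<m$, and $\bigcup_{|i|<m}\sigma^iF=X$. So consecutive elements of $P_x:=\{p\in\Z:\sigma^px\in F\}$ differ by at least $m$ and at most $2m-1\le5$.

Fix an injection from the words of length $5$ into $[0,1]$, and let $s_x(p)$ be the image of $x_{p-4}\cdots x_p$. Let $f(x)$ be the value at $0$ of the potential that Proposition \ref{prop:construction} assigns to $(P_x,s_x)$. This potential is then $V_x$.

Since $F$ is clopen, part (ii) gives $f\in\lip(X,d_\theta)$. Part (i) gives $(-\tau,\tau)\subseteq\cO_f$, and part (iii) shows that $f$ is non-constant. If $m=3$, then by (iii) the potential $V_x$ determines $P_x$ and $s_x$, and hence $x$.
\end{proof}

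\begin{proof}[Proof of Corollary \ref{cor:E}]
If there is no fixed point, apply Theorem \ref{thm:D} and (F3). Suppose that there is a fixed point. Gibbs measures are ergodic and fully supported, and have local product structure. So by the main theorem of \cite{ADZ}, the Lyapunov exponent of any non-constant H\"older $f$ vanishes only on a discrete set of energies. By the Ishii--Pastur theorem (see \cite{DF}), the absolutely continuous spectrum is almost surely empty.

For the last statement, let $X$ consist of the binary sequences in which the digit $1$ recurs at successive distances $3$ or $4$. This is a mixing shift of finite type on which $\sigma^2$ has no fixed point. Its measure of maximal entropy has positive entropy, is Bernoulli, and has exponential decay of correlations for H\"older functions \cite{Bow}. Take $f$ as in Theorem \ref{thm:D}, with $x\mapsto V_x$ injective.
\end{proof}

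\begin{proof}[Proof of Theorem \ref{thm:F}]
The system is aperiodic, so by Rokhlin's lemma there is a set of positive measure all of whose return times are at least $6$. Every integer greater than or equal to $6$ is a sum of threes and fours. Subdividing each return interval by a fixed rule, we obtain a measurable set $F$ which almost every orbit visits at successive distances $3$ or $4$.

Let $\iota:\Omega\to[0,1]$ be a Borel injection. For almost every $\omega$, define a pattern by
\[
 P_\omega:=\{p\in\Z:T^p\omega\in F\},\qquad s_\omega(p):=\iota(T^p\omega).
\]
Let $f(\omega)$ be the value at $0$ of its potential, with $\theta=1/2$, say. By Proposition \ref{prop:construction}(iii), $V_\omega$ determines $(P_\omega,s_\omega)$, and hence $\omega$. So $\omega\mapsto V_\omega$ is an equivariant Borel injection on an invariant set of full measure, and is therefore an isomorphism onto its image. The spectral statement, with $J=(-\tau,\tau)$, follows from Proposition \ref{prop:construction}(i) and (F3).
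\end{proof}

\end{document}
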